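\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\def\H{{\cal H}}
\def\B{{\mathbb B}}
\def\C{{\mathbb C}}
\def\D{{\mathbb D}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\la{\langle}
\def\ra{\rangle}
\def\bp{\noindent{\sc Proof: }}
\def\ep{\hfill$\Box$\par\medskip}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Cdim}{Confdim}

\begin{document}
\title{Equivalent Complete Nevanlinna-Pick Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study when a Hilbert function space has an equivalent norm whose kernel is a
complete Nevanlinna-Pick kernel. The Sobolev space of a graph of bounded degree
always has equivalent norms in which the matrix Pick theorem holds with a constant
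arbitrarily close to $1$. We characterize the graphs for which the constant $1$ can
be attained. For the Cayley graph of a hyperbolic group, it can be attained if and
only if the boundary has conformal dimension less than $2$. For the square lattice it
cannot. The last obstruction applies to all kernels. It shows that the Dirichlet
space of the bidisk and the Sobolev spaces of $\R^d$, $d\geq 2$, have no equivalent
complete Nevanlinna-Pick norm, and that $H^\infty$ of a plane domain need not be the
multiplier algebra of any complete Nevanlinna-Pick kernel on that domain.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Let $\H$ be a Hilbert space of functions on a set $X$, with reproducing kernel
$k(x,y)=\la k_y,k_x\ra$. We assume that the functions $k_x$ are linearly independent,
and put $\hat k_x=k_x/\|k_x\|$. For two kernels, $k\leq k'$ means that $k'-k$ is
positive semi-definite. Products of kernels are taken pointwise, and by Schur's theorem
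they respect this order. Two kernels give the same space, with equivalent norms,
exactly when each is dominated by a constant multiple of the other \cite{aro}.

If a multiplier of $\H\otimes\C^\nu$ of norm at most one takes the values
$\Lambda_1,\dots,\Lambda_n$ at the points $x_1,\dots,x_n$, then
\begin{equation}\label{pick}
\bigl[(I-\Lambda_i\Lambda_j^*)\,k(x_i,x_j)\bigr]_{i,j=1}^n\ \geq\ 0 .
\end{equation}
The {\it Pick constant} of $k$ is the infimum of the numbers $C$ such that, for all $n$
and $\nu$, any data satisfying (\ref{pick}) can be interpolated by a multiplier of norm at
most $C$. The kernel is a {\it complete Nevanlinna-Pick kernel} if its Pick constant is $1$.

These kernels were characterized by McCullough \cite{mcc} and Quiggin \cite{qui}. We shall
use the form of the result given by Agler and McCarthy
\cite[Lemma 1.1, Theorems 3.1 and 4.2]{am}. A complete Nevanlinna-Pick kernel splits $X$
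into pieces, with $k(x,y)\neq0$ exactly when $x$ and $y$ are in the same piece. A kernel
without zeros is a complete Nevanlinna-Pick kernel if and only if
\begin{equation}\label{rep}
k(x,y)=\frac{w(x)\overline{w(y)}}{1-\la b(x),b(y)\ra},
\end{equation}
where $w$ vanishes nowhere and $b$ maps $X$ into the open unit ball of a Hilbert space.

This criterion is very sensitive to the norm. The kernel $-\log(1-x\bar y)/(x\bar y)$ of
the Dirichlet space satisfies it \cite{ag1}, and the equivalent kernel $1-\log(1-x\bar y)$
does not. Many of its consequences, such as the description of interpolating sequences
\cite{ahmr1}, do not change when the norm is replaced by an equivalent one. So a space is
often brought into the theory by renorming it, as was done for Hardy spaces of finitely
connected domains \cite{ars} and for radially weighted Besov spaces \cite{ahmr2}. (For
recent work on particular norms, see \cite{ehp,lr}.) We shall say that $\H$ is
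{\it renormable} if it has an equivalent norm whose kernel is a complete Nevanlinna-Pick
kernel, and we ask which spaces are renormable.

A renormable space has a finite Pick constant. The converse would be the isomorphic version
of the McCullough-Quiggin theorem. We shall see that it is false, and that the missing
condition is geometric.

In Section~\ref{s1} we consider the Sobolev space $W(\Gamma)$ of a graph $\Gamma$ of bounded
degree; when $\Gamma$ is one edge, this is the space studied in \cite{ag2}. We show that
$W(\Gamma)$ always has equivalent norms with Pick constant arbitrarily close to $1$.

In Section~\ref{s2} we prove that $W(\Gamma)$ is renormable if and only if there is a
Lipschitz map from $\Gamma$ into complex hyperbolic space that takes the vertices to a
Carleson sequence for the Drury-Arveson space. In particular, renormability depends only on
the quasi-isometry class of $\Gamma$.

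In Section~\ref{s3} we show that the square lattice has no such map. This is an obstruction
for arbitrary kernels, and we apply it to some classical spaces.

In Section~\ref{s4} we prove the main theorem: if $\Gamma$ is a Cayley graph of a
non-elementary hyperbolic group $\Pi$, then
\[
W(\Gamma)\ \hbox{is renormable}\quad\Longleftrightarrow\quad \Cdim(\partial\Pi)<2 ,
\]
where $\Cdim$ is the Ahlfors regular conformal dimension.

The dictionary between (\ref{rep}) and complex hyperbolic geometry was developed by Rochberg
\cite{roc}. Hartz \cite{har} used the metric geometry of the ball to show that the Dirichlet
space cannot be realized in finitely many variables, even after renorming; here the number of
variables is unrestricted. The passage to the real part of the kernel is taken from
\cite{ars}. The use of summable gradients and modulus in Section~\ref{s4} follows ideas of
Bourdon and Pajot \cite{bp}, Bourdon and Kleiner \cite{bk} and Pansu \cite{pan}. Related
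obstructions to Lipschitz maps into hyperbolic spaces are studied in \cite{hmt,hm}.

\section{Almost Complete Nevanlinna-Pick kernels}\label{s1}

Let $\Gamma$ be a connected simple graph of bounded degree, with vertex set $V$ and at least
one edge. Identify each edge with a unit interval. The space $W=W(\Gamma)$ consists of the
continuous functions on $\Gamma$ that are absolutely continuous on each edge, and for which
\[
\|f\|_t^2=\int_\Gamma |f|^2+t^2|f'|^2
\]
is finite. Here $t>0$. These norms are all equivalent, and after this section we take $t=1$.
The {\it star} $S_v$ of a vertex $v$ is the union of the closed edges containing $v$.

We need the following version of the results of \cite{ag2,qui} on intervals; see
\cite{roc} for discrete trees. Its proof is given after that of the theorem.

\begin{lemma}\label{tree}
If $T$ is a finite tree, the kernel of $(W(T),\|\cdot\|_t)$ is a complete Nevanlinna-Pick
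kernel.
\end{lemma}

\begin{theorem}\label{almost}
The Pick constant of $(W(\Gamma),\|\cdot\|_t)$ is at most $(1+4t)(1+\pi t)^2$.
\end{theorem}

\bp
In any Hilbert function space, (\ref{pick}) says that the operator
$k_{x_i}\otimes\xi\mapsto k_{x_i}\otimes\Lambda_i^*\xi$ is a contraction. Taking adjoints, this
is equivalent to the following: for every $f$ in $\H\otimes\C^\nu$ there is $g$ with
$\|g\|\leq\|f\|$ and $g(x_i)=\Lambda_if(x_i)$ for all $i$. Assume that this holds in $W(\Gamma)$.

Fix $v$, and let $l$ be the distance to $v$. Let $\eta$ equal $1$ where $l\leq3/4$, and decrease
linearly to $0$ at $l=1$. If $f\in W(S_v)\otimes\C^\nu$, then $\eta f$, extended by zero, is in
$W(\Gamma)\otimes\C^\nu$, and $\|\eta f\|_t\leq(1+4t)\|f\|_t$. Apply the assumption to $\eta f$ and
restrict to $S_v$. We find that the data $\Lambda_i/(1+4t)$, at those points with $l(x_i)\leq3/4$,
satisfy (\ref{pick}) in $W(S_v)$. By Lemma~\ref{tree} there is a multiplier $\Phi_v$ of
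$W(S_v)\otimes\C^\nu$, of norm at most $1+4t$, with $\Phi_v(x_i)=\Lambda_i$ at these points.

We glue the $\Phi_v$ by the usual quadratic partition of unity. Let $\chi_v$ be $1$ where
$l\leq1/4$, be $\cos\pi(l-1/4)$ where $1/4\leq l\leq3/4$, and be $0$ elsewhere. Then
$\sum\chi_v^2=1$ and $\sum|\chi_v'|^2\leq\pi^2$. Therefore the maps
\[
f\mapsto(\chi_vf)_v\qquad\hbox{and}\qquad(g_v)_v\mapsto\sum_v\chi_vg_v
\]
between $W(\Gamma)\otimes\C^\nu$ and $\bigoplus_vW(S_v)\otimes\C^\nu$ both have norm at most $1+\pi t$.
Composing them with $\bigoplus\Phi_v$ shows that $\Phi=\sum\chi_v^2\Phi_v$ is a multiplier of norm at most
$(1+4t)(1+\pi t)^2$. It interpolates the data.
\ep

\noindent{\sc Proof of Lemma \ref{tree}: }
The kernel $k$ is real and continuous. Let $g(x,y)=\la\hat k_y,\hat k_x\ra$. Suppose that $y$ lies
strictly between $x$ and $z$, and let $U$ be the component of $T\setminus\{y\}$ containing $z$. The
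function $f=k_x-\frac{k(x,y)}{k(y,y)}k_y$ vanishes at $y$, so $1_Uf\in W(T)$. As $1_Uf$ vanishes at
$x$ and $y$, it is orthogonal to $f$. Hence $f=0$ on $U$, and
\[
g(x,z)=g(x,y)g(y,z).
\]
It follows by continuity that $g$ has no zeros.

Fix a point $o$. As $|g|\leq1$, the function $1-g(o,x)^2$ increases along arcs from $o$, so it
equals $\mu([o,x])$ for some positive measure $\mu$. Then
\[
1-\frac{g(x,o)g(o,y)}{g(x,y)}=\mu([o,x]\cap[o,y]) .
\]
This is a positive semi-definite kernel with values in $[0,1)$, so $k$ has the form (\ref{rep}).
\ep

\section{Characterization of renormable Sobolev spaces}\label{s2}

Let $\B$ be the open unit ball of a complex Hilbert space of any dimension, and let $H^2(\B)$ be the
Drury-Arveson space, with kernel $1/(1-\la z,z'\ra)$. Put
\[
\rho(z)=(1-\|z\|^2)^{1/2},\qquad\sigma(z,z')=|1-\la z,z'\ra|^{1/2},\qquad
G(z,z')=\frac{\rho(z)\rho(z')}{1-\la z,z'\ra}.
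\]
The hyperbolic metric $\beta$ is given by $\cosh\beta=1/|G|$. We use two facts from
\cite[Theorem 2.2.2 and Proposition 5.1.2]{rud}, which hold in every dimension. The function $\sigma$
satisfies the triangle inequality. For each $o\in\B$ there is an automorphism $\theta$ of $\B$ with
$\theta(o)=0$ and
\begin{equation}\label{aut}
1-\la\theta z,\theta z'\ra=\frac{\rho(o)^2\,(1-\la z,z'\ra)}{(1-\la z,o\ra)(1-\la o,z'\ra)} .
\end{equation}
Notice that $\sigma(z,z)=\rho(z)=1/\cosh\beta(0,z)$, and that
\begin{equation}\label{real}
2\re(1-\la z,z'\ra)=\rho(z)^2+\rho(z')^2+\|z-z'\|^2 .
\end{equation}
So if $\beta(z,z')\leq R$, then
\begin{equation}\label{near}
\rho(z')\leq e^R\rho(z),\qquad\sigma(z,z')\leq e^R\rho(z),\qquad\|z-z'\|\leq2e^R\rho(z).
\end{equation}

A family $(z_v)$ in $\B$ is {\it Carleson with constant $K$} if
$\sum\rho(z_v)^2|f(z_v)|^2\leq K\|f\|^2$ for all $f\in H^2(\B)$. Equivalently, the Gram matrix
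$[G(z_u,z_v)]$ has norm at most $K$. By (\ref{aut}) this condition is preserved by automorphisms.
Taking $f=1$, we get
\begin{equation}\label{mass}
\sum_v\rho(\theta z_v)^2\leq K\qquad\hbox{for every automorphism }\theta .
\end{equation}
A {\it Carleson map} of a graph, with constants $R$ and $K$, is a family $(z_v)$ indexed by the vertices
that is Carleson with constant $K$ and has $\beta(z_u,z_v)\leq R$ whenever $u$ and $v$ are adjacent.
Carleson maps pull back under Lipschitz maps of bounded multiplicity. So among graphs of bounded
degree, the existence of one is a quasi-isometry invariant.

For any kernel $k$, let $\delta_k(x,y)=(1-|\la\hat k_x,\hat k_y\ra|^2)^{1/2}$. This is the distance from
$\hat k_x$ to $\C k_y$. Call a family $(x_v)$ {\it Bessel} for $k$ if the Gram matrix of the vectors
$\hat k_{x_v}$ is bounded.

\begin{lemma}\label{tomap}
Let $(x_v)$ be points of $X$ indexed by the vertices of a connected graph.

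{\rm(a)} Let $s$ be a complete Nevanlinna-Pick kernel on $X$. If $(x_v)$ is Bessel for $s$, and the
supremum of $\delta_s(x_u,x_v)$ over adjacent $u,v$ is less than $1$, then the graph has a Carleson map.

{\rm(b)} Let $k$ be the kernel of a renormable space on $X$. There is $\eta>0$, depending only on $k$, such
that the graph has a Carleson map provided that $(x_v)$ is Bessel for $k$ and $\delta_k(x_u,x_v)\leq\eta$
for adjacent $u,v$.
\end{lemma}

\bp
(a) Since $s(x_u,x_v)\neq0$ for adjacent $u,v$, all the points lie in one piece of $X$, on which $s$ has the
form (\ref{rep}). Put $z_v=b(x_v)$. Up to unimodular rescaling, $[G(z_u,z_v)]$ is the Gram matrix of the
vectors $\hat s_{x_v}$.

(b) Let $s$ be a complete Nevanlinna-Pick kernel with $C^{-1}k\leq s\leq Ck$. Then $s$ and $k$ have the same
Bessel families, and $\delta_s\leq C\delta_k$. Take $\eta=1/(2C)$ and apply (a).
\ep

\begin{lemma}\label{stable}
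If $(z_v)$ is Carleson with constant $K$ and $\beta(z_v,z_v')\leq R$ for all $v$, then $(z_v')$ is Carleson
with a constant depending only on $K$ and $R$.
\end{lemma}

\bp
A positive matrix $A$ and its entrywise real part satisfy $\|\re A\|\leq\|A\|\leq2\|\re A\|$. By (\ref{real}),
\begin{equation}\label{reG}
\re G(z,z')=\frac{\rho(z)\rho(z')\bigl(\rho(z)^2+\rho(z')^2+\|z-z'\|^2\bigr)}{2\sigma(z,z')^4}>0 .
\end{equation}
Use (\ref{near}), the triangle inequalities, and $\rho(z)\leq\sqrt2\,\sigma(z,z')$. They show that each factor in
(\ref{reG}) changes by a bounded ratio when $z$ or $z'$ is moved a distance at most $R$. The norm of a matrix
with positive entries is monotone in the entries.
\ep

\begin{theorem}\label{crit}
The space $W(\Gamma)$ is renormable if and only if $\Gamma$ has a Carleson map.
\end{theorem}

\bp
Let $k$ be the kernel of $W$. On any edge $e$ we have $\max_e|f|^2\leq2\int_e|f|^2+|f'|^2$. Testing on tent
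functions shows that $k(x,x)$ is bounded below.

(Necessity): Divide each edge into $n$ equal parts. The vertices of the new graph form a Bessel family for $k$.
Adjacent ones satisfy $\|k_x-k_y\|\leq n^{-1/2}$, so for large $n$ Lemma~\ref{tomap}(b) gives a Carleson map of the
new graph. Restrict it to $V$.

(Sufficiency): Let $(z_v)$ be a Carleson map. The constants below depend only on $R$, $K$ and the bound on the degree.

{\it Step 1.} Extend $v\mapsto z_v$ and $v\mapsto\rho(z_v)$ affinely over the edges, to functions
$b:\Gamma\to\B$ and $w:\Gamma\to(0,1]$. Let
\[
s_0(x,y)=\frac{w(x)w(y)}{1-\la b(x),b(y)\ra}.
\]
We claim that $s_0\leq Ck$.

Consider an edge $e$ from $u$ to $v$. Let $h=\rho(z_u)^2$, $\Delta=z_v-z_u$, and $z_e(\tau)=z_u+\tau\Delta$ for
$\tau\in\C$. By (\ref{near}),
\begin{equation}\label{edge}
\|\Delta\|^2\leq Ch,\qquad|\la\Delta,z_u\ra|\leq Ch,\qquad c\sqrt h\leq w\leq C\sqrt h,\qquad|w'|\leq C\sqrt h
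\end{equation}
on $e$. The function
\[
1-\|z_e(\tau)\|^2=h-2\re(\tau\la\Delta,z_u\ra)-|\tau|^2\|\Delta\|^2
\]
is at least $e^{-2R}h$ on $[0,1]$, by concavity, and has gradient at most $Ch$ for $|\tau|\leq2$. So it is comparable
to $h$ on a compact neighborhood $\cal N$ of $[0,1]$ that does not depend on $e$. Also
$|1-\la z_e(\tau),z_u\ra|\leq Ch$ on $\cal N$. Therefore $z_e({\cal N})$ lies in $\B$, within a bounded hyperbolic
distance of $z_u$.

Let $f\in H^2(\B)$, and let $\zeta_e$ be a point of $z_e({\cal N})$ at which $|f|$ is largest. By Cauchy's estimate,
\[
\int_e|w\,(f\circ b)|^2+|(w\,(f\circ b))'|^2\leq C\rho(\zeta_e)^2|f(\zeta_e)|^2 .
\]
By Lemma~\ref{stable} and the bound on the degree, the sum over $e$ is at most $C\|f\|^2$. Thus
$f\mapsto w\,(f\circ b)$ is bounded from $H^2(\B)$ to $W$, which is the claim.

{\it Step 2.} Let $W_v$ be the subspace of functions in $W$ that vanish off the interior of $S_v$ and at the
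neighbors of $v$. Let $k^v$ be its kernel, and let $F=\sum_vk^v$. The map $(f_v)\mapsto\sum f_v$ from
$\bigoplus W_v$ to $W$ is bounded, and a partition of unity by tent functions shows that it is onto. Hence
$ck\leq F\leq Ck$.

We also have $k^2\leq Ck$. This says that restriction to the diagonal is bounded from $W\otimes W$ to $W$. To see
that it is, let $\Psi$ be a finite sum of elementary tensors. Then
\[
|\Psi(x,x)|^2+|\partial_1\Psi(x,x)|^2\leq2\|\Psi(x,\cdot)\|_W^2+2\|\partial_1\Psi(x,\cdot)\|_W^2 ,
\]
and the integral of the right side over $x$ is $2\|\Psi\|^2$. The same argument applies to $\partial_2\Psi$.

{\it Step 3.} By Steps 1 and 2, $s_0^{n+1}F^n\leq C_1^{n+1}k$ for some $C_1$ and all $n\geq0$. Let
$\varepsilon=1/(2C_1)$, and define
\[
s=\sum_{n\geq0}\varepsilon^ns_0^{n+1}F^n .
\]
Then $s\leq2C_1k$. Summing the series,
\[
s(x,y)=\frac{w(x)w(y)}{1-\bigl[\la b(x),b(y)\ra+\varepsilon w(x)w(y)F(x,y)\bigr]} .
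\]
The kernel in brackets is positive semi-definite, and it is less than $1$ on the diagonal because the series
converges there. So $s$ has the form (\ref{rep}).

It remains to bound $s$ from below. Let $g_v(x)=s_0(x,v)^2$. Since $s_0(v,v)=1$, we have
$s_0(x,y)^2\geq g_v(x)\overline{g_v(y)}$ as kernels. By (\ref{edge}), the function
\[
\frac1{g_v(x)}=\left(\frac{1-\la b(x),z_v\ra}{w(x)\rho(z_v)}\right)^2
\]
and its derivative are bounded on $S_v$, uniformly in $v$. So it is a multiplier of $W_v$ of bounded norm, and
$g_v(x)\overline{g_v(y)}k^v(x,y)\geq ck^v(x,y)$. Therefore
\[
s\ \geq\ \varepsilon\sum_vs_0^2k^v\ \geq\ c\varepsilon F\ \geq\ c'k .
\]
Thus $s$ is a complete Nevanlinna-Pick kernel for an equivalent norm on $W$.
\ep

\section{Planar grids}\label{s3}

The real points of the unit ball of $\C^{m+1}$ form the Klein model of real hyperbolic space, and on them
$G=1/\cosh\beta$. In the coordinates of the upper half-space $\R^m\times(0,\infty)$ this reads
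\begin{equation}\label{half}
G\bigl((x,r),(y,r')\bigr)=\frac{2rr'}{|x-y|^2+r^2+r'^2}.
\end{equation}
If we place an $N$-by-$N$ grid at height one, the Gram matrix has norm of order $\log N$. The next theorem says
that no other position keeps the norm bounded.

\begin{theorem}\label{grid}
If the grid $Q=\{0,\dots,N\}^2$ has a Carleson map with constants $R$ and $K$, then $\log N\leq CK^5$, where
$C$ depends only on $R$.
\end{theorem}

\bp
We can assume that $N=2^J$, that $(N+1)^2\geq2K$, and that $\B$ is finite dimensional. Let $A=e^R$. All constants
depend only on $R$.

{\it Step 1.} We first center the points, as in Hersch's argument \cite{her}. The function
$o\mapsto\sum_x\log\cosh\beta(o,z_x)$ is proper, so it has a minimum. Move a minimizing point to $0$ by an
automorphism. Differentiating at $0$ gives $\sum z_x=0$.

Write $\rho_x=\rho(z_x)$ and $n=N+1$. By (\ref{mass}), $\sum\rho_x^2\leq K$, so
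\[
\sum_{x,y}\|z_x-z_y\|\geq\frac12\sum_{x,y}\|z_x-z_y\|^2=n^2\sum_x\|z_x\|^2\geq\frac{n^4}2 .
\]
For $I\subseteq Q$, let $\osc I$ be the Euclidean diameter of $\{z_x:x\in I\}$. The row through $x$ meets the column
through $y$, so $\|z_x-z_y\|$ is at most the sum of their oscillations. Interchanging rows and columns if necessary,
we get
\begin{equation}\label{rows}
\sum_{{\rm rows}\ I}\osc I\geq N/4 .
\end{equation}

{\it Step 2.} Extend $x\mapsto\rho_x$ by zero to $\Z^2$, and let $M\rho$ be its Hardy-Littlewood maximal function.
Let $E=\{x\in Q:M\rho(x)\leq\lambda\}$, where $\lambda=C_0K/N$. By the maximal theorem on $\ell^2$, we can choose $C_0$
so that
\begin{equation}\label{bad}
\sum_{x\notin E}\rho_x\leq\frac1\lambda\sum_x(M\rho(x))^2\leq\frac N{128A}.
\end{equation}

If a function $u$ on $Q$ satisfies $|u(x)-u(x')|\leq A\rho_x$ for adjacent $x,x'$, then
\[
|u(x)-u(y)|\leq C|x-y|\,(M\rho(x)+M\rho(y)).
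\]
This is Haj\l asz's pointwise inequality, obtained by telescoping the $\ell^1$ Poincar\'e inequality on subsquares
\cite[Section 3]{hk}. By (\ref{near}) it applies to $u(x)=\sigma(z_x,z_y)$, for which $u(y)=\rho_y$. Hence
$\sigma(z_x,z_y)\leq C\lambda|x-y|$ for distinct $x,y\in E$. Test the Gram matrix on the indicator function of $E$,
and use (\ref{reG}):
\begin{equation}\label{energy}
Kn^2\ \geq\ \sum_{x,y\in E}\re G(z_x,z_y)\ \geq\ \frac c{\lambda^4}
\sum_{x\neq y\in E}\frac{\rho_x\rho_y\|z_x-z_y\|^2}{|x-y|^4}.
\end{equation}
We shall show that every dyadic scale contributes at least $cN^{-2}$ to the last sum.

{\it Step 3.} For a set $I$ of consecutive points in a row, put
\[
t(I)=\max\Bigl(0,\ \frac{\osc I}{8A}-\sum_{x\in I\setminus E}\rho_x\Bigr).
\]
We claim that for every vector $\xi$,
\begin{equation}\label{seg}
\sum_{x\in I\cap E}\rho_x\geq t(I)\qquad\hbox{and}\qquad\sum_{x\in I\cap E}\rho_x\|z_x-\xi\|^2\geq t(I)^3 .
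\end{equation}
Let $d=\osc I$, and let $I'$ be the set of $x\in I$ with $\|z_x-\xi\|\geq d/4$. By (\ref{near}), a step from $x$ to a
neighbor moves $z_x$ by at most $2A\rho_x$. If $I'=I$, this gives $2A\sum_{I'}\rho_x\geq d$. Otherwise, start at a point
with $\|z_x-\xi\|\geq d/2$ and walk along $I$ until we first leave $I'$; this gives $2A\sum_{I'}\rho_x\geq d/4$. In either
case $\sum_{I'\cap E}\rho_x\geq t(I)$. As $d/4\geq t(I)$, (\ref{seg}) follows.

{\it Step 4.} Fix $r=2^j$, with $1\leq j\leq J$. Cut each row into $N/r$ segments of length $r$, consecutive segments
having a common endpoint. By (\ref{rows}) and (\ref{bad}), the sum of $t(I)$ over all the segments is at least $N/(64A)$.

Stack the segments into $(N/r)^2$ boxes $S$, each made of $r$ or $r+1$ segments in consecutive rows. Each box has diameter at
most $2r$, and each point is in at most two boxes. Let $T(S)$ be the sum of $t(I)$ over the segments of $S$. By (\ref{seg}) and
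H\"older's inequality,
\[
\sum_{x,y\in S\cap E}\rho_x\rho_y\|z_x-z_y\|^2\geq T(S)\sum_{I\subseteq S}t(I)^3\geq\frac{T(S)^4}{4r^2}.
\]
By H\"older's inequality again, $\sum_ST(S)^4\geq cN^4(r/N)^6$. Therefore
\[
r^{-4}\sum_{x,y\in E,\ |x-y|\leq2r}\rho_x\rho_y\|z_x-z_y\|^2\geq cN^{-2}.
\]
Now add over $j$. The sum of $r^{-4}$ over dyadic $r\geq|x-y|/2$ is at most $C|x-y|^{-4}$, so (\ref{energy}) gives
$Kn^2\geq cJ\lambda^{-4}N^{-2}$. As $\lambda=C_0K/N$, we get $J\leq CK^5$.
\ep

In particular the lattice quadrant has no Carleson map. Combining this with Theorems~\ref{almost} and~\ref{crit}, we see that the
McCullough-Quiggin theorem has no isomorphic, or even almost isometric, version.

\begin{cor}
Let $\Gamma$ be the square lattice, or a Cayley graph of any finitely generated group containing $\Z^2$. For every
$\varepsilon>0$ the space $W(\Gamma)$ has an equivalent norm with Pick constant less than $1+\varepsilon$, but it has no equivalent
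norm with Pick constant $1$.
\end{cor}

The obstruction also applies to spaces that have nothing to do with graphs.

\begin{cor}
None of the following spaces is renormable.

{\rm(a)} The Sobolev space $W^{\alpha,2}(\R^d)$, for $d\geq2$ and $\alpha>d/2$.

{\rm(b)} The Dirichlet space of the polydisk $\D^d$, $d\geq2$, whose kernel is $\prod_i(1-\log(1-x_i\bar y_i))$.

{\rm(c)} The space on $\D^d$, $d\geq2$, with kernel $\prod_i(1-x_i\bar y_i)^{-\alpha_i}$, where all $\alpha_i>0$.
\end{cor}

\bp
By Lemma~\ref{tomap}(b) and Theorem~\ref{grid}, it is enough to find Bessel families, indexed by $i,j\geq0$, in which adjacent points
are uniformly and arbitrarily close in $\delta_k$. We use the points $(r_i,r_j,0,\dots,0)$, where $r_i$ depends on a small
$\varepsilon>0$.

In (a), take $r_i=\varepsilon i$. The kernel is a continuous, exponentially decreasing function of $x-y$.

In (b) and (c), the Gram matrix is the tensor product of two one-variable Gram matrices. In (b), choose $r_i\in[0,1)$ with
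$1-\log(1-r_i^2)=e^{\varepsilon i}$. For $i\leq j$ we have $(1-r_i^2)/2\leq1-r_ir_j\leq1-r_i^2$, so the one-variable entries lie between
$e^{-\varepsilon|i-j|/2}$ and $2e^{-\varepsilon|i-j|/2}$. In (c), take $r_i=\tanh\varepsilon i$. The one-variable entries are then positive
powers of $1/\cosh\varepsilon(i-j)$.
\ep

If $\Omega$ is bounded by finitely many disjoint smooth curves, then $H^\infty(\Omega)$ is the multiplier algebra of a complete
Nevanlinna-Pick kernel, with an equivalent norm \cite{ars}. This does not extend to all plane domains.

\begin{cor}
Let $\Omega$ be the plane with the closed disks of radius $1/4$ about the Gaussian integers removed. No complete Nevanlinna-Pick kernel on
$\Omega$ has $H^\infty(\Omega)$ as its set of multipliers.
\end{cor}

\bp
For each Gaussian integer $v$, let $x_v=v+1/3$ and $f_v(x)=(3(x-v))^{-p}$, where $p\geq3$ is an integer. Then $\sum|f_v|$ is bounded on
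$\Omega$, $f_v(x_v)=1$, and $3|x_u-v|\geq2$ for $u\neq v$. For large $p$ the matrix $[f_v(x_u)]$ is within $1/2$ of the identity on
$\ell^\infty$. So $(x_v)$ is an interpolating sequence for $H^\infty(\Omega)$.

Suppose that $s$ were such a kernel. By the closed graph theorem, every choice of signs is interpolated on $(x_v)$ by a multiplier of norm at
most $C$. Applying the adjoints of these multipliers gives
$\|\sum c_v\hat s_{x_v}\|\leq C\|\sum\pm c_v\hat s_{x_v}\|$. Averaging over the signs shows that $(x_v)$ is Bessel for $s$.

By the Pick property at two points, there is a multiplier $\phi$ of norm at most one with $\phi(x_u)=0$ and $\phi(x_v)=\delta_s(x_u,x_v)$. It
satisfies $\|\phi\|_\infty\leq1$. By normal families and the periodicity of $\Omega$, the numbers $\delta_s(x_u,x_v)$ for adjacent $u,v$ are
therefore bounded away from $1$. Now Lemma~\ref{tomap}(a) contradicts Theorem~\ref{grid}.
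\ep

Quadratic growth is the threshold in Theorem~\ref{grid}. Suppose that the vertex set of $\Gamma$ is a doubling metric space in which balls of
radius $r\geq1$ have at most $Cr^q$ points, with $q<2$. Choose $q/2<\alpha<1$. By Assouad's theorem \cite{ass}, the $\alpha^{\rm th}$ power of a
doubling metric has a bi-Lipschitz embedding in some $\R^m$. Place the image at height one in (\ref{half}). The Gram matrix has bounded row sums,
so $W(\Gamma)$ is renormable.

\section{Hyperbolic groups}\label{s4}

Let $\Pi$ be a non-elementary Gromov hyperbolic group. The {\it conformal dimension} $\Cdim(\partial\Pi)$ is the infimum of those $q$ for which
$\partial\Pi$ has an Ahlfors $q$-regular metric quasisymmetrically equivalent to a visual metric. Let $Z$ be $\partial\Pi$ with such a metric,
written $|x-y|$ and scaled to have diameter less than $1$. We shall use two known results.

Fix $a>1$ and $\lambda\geq3$, and let $Z_n$ be a maximal $a^{-n}$-separated subset of $Z$, for $n\geq0$. The {\it filling} $Y$ is the graph whose
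vertices are the pairs $(n,x)$ with $x\in Z_n$. Distinct vertices $(n,x)$ and $(n',x')$ are adjacent if $|n-n'|\leq1$ and
$|x-x'|\leq\lambda a^{-\min(n,n')}$. The first result is that $Y$ has bounded degree and is quasi-isometric to the Cayley graphs of $\Pi$
\cite[Section 2]{bp}. By moving up through the points of the $Z_i$ nearest to $x$ and $x'$, one sees that for each $A$ there is $C(A)$ with
\begin{equation}\label{fill}
|n-n'|\leq A,\quad|x-x'|\leq Aa^{-n}\quad\Longrightarrow\quad{\rm dist}_Y\bigl((n,x),(n',x')\bigr)\leq C(A).
\end{equation}

A {\it chain of level $n$} is a finite sequence in $Z_n$ whose consecutive terms are at distance at most $\lambda a^{-n}$. For $x\in Z_n$ and
$N\geq1$, let ${\cal C}(x,n,N)$ be the set of chains of level $n+N$ that start in the open ball $B(x,a^{-n})$ and end outside $B(x,2a^{-n})$. A
function $\omega\geq0$ on $Z_{n+N}$ is {\it admissible} for this family if its sum over the points of each chain is at least $1$. The
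{\it $p$-modulus} of the family is the minimum of $\sum\omega^p$ over admissible $\omega$. Let $M_p(N)$ be the supremum of these moduli over $n$
and $x$. The second result is one half of a theorem of Carrasco Piaggio \cite{car}, also due to Keith and Kleiner (see \cite{mur} for another
account): for suitably large $a$ and $\lambda$,
\begin{equation}\label{mod}
M_p(N)\to0\ \hbox{ as }N\to\infty\quad\Longrightarrow\quad\Cdim(\partial\Pi)\leq p .
\end{equation}
Our estimate for $M_p$ will hold for all $a$ and $\lambda$.

Every chain in ${\cal C}(x,n,N)$ has an initial piece in the same family that stays in the ball $B(x,(2+\lambda)a^{-n})$. So extremal functions
are supported in this ball, which contains at most $Ca^{qN}$ points of $Z_{n+N}$. In particular $M_p(N)$ is finite.

A Carleson map need not be a quasi-isometric embedding, and we must rule out that it collapses chains. The next lemma does this. Again we postpone
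the proof.

\begin{lemma}\label{binary}
Given $R\geq1$ and $K$, there are $\delta>0$ and an integer $i$ with the following property. Let $(z_v)$ be a Carleson map, with constants $R$ and
$K$, of the rooted binary tree of depth $g\geq i$. Suppose that the image of the root is within hyperbolic distance $R$ of $0$. Then there are leaves
$y,y'$, possibly equal, with $\sigma(z_y,z_{y'})>\delta$.
\end{lemma}

\begin{theorem}\label{main}
Let $\Gamma$ be a Cayley graph of a non-elementary hyperbolic group $\Pi$, with respect to a finite generating set. Then $W(\Gamma)$ has an equivalent
norm whose kernel is a complete Nevanlinna-Pick kernel if and only if $\Cdim(\partial\Pi)<2$.
\end{theorem}

\bp
By Theorem~\ref{crit} and quasi-isometry invariance, $W(\Gamma)$ is renormable if and only if one, and then every, filling $Y$ has a Carleson map.

(Sufficiency): Choose the metric on $Z$ to be regular of dimension less than $2$. Raise it to a power slightly less than $1$ and apply Assouad's
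theorem. We can then assume that $Z\subset\R^m$ and that $Z$ is $q$-regular, with $q<2$. Take $a=2$, and send the vertex $(n,x)$ to the point
$(x,2^{-n})$ of the upper half-space. By (\ref{half}), adjacent vertices go to points a bounded distance apart.

We bound the Gram matrix by Schur's test. Fix a vertex $(n,x)$ and a level $j$. Put $r=2^{-n}$, $r'=2^{-j}$ and $t=\max(r,r')$. A ball of radius
$2^lt$ contains at most $C(2^lt/r')^q$ points of $Z_j$. As $q<2$, summing over dyadic annuli gives
\[
\sum_{y\in Z_j}G\bigl((x,r),(y,r')\bigr)\,r'^{\,q/2}\ \leq\ C\,\frac{rr'}{t^2}\Bigl(\frac t{r'}\Bigr)^qr'^{\,q/2}
\ =\ Cr^{q/2}\,2^{-|n-j|(1-q/2)} .
\]
The sum over $j$ is at most $Cr^{q/2}$. So the Gram matrix is bounded.

(Necessity): Let $(z_v)$ be a Carleson map of $Y$, with Carleson constant $K$. Fix an integer $\ell$ with $a^\ell\geq\max(9,\lambda)$. Fix $n$ and
$x\in Z_n$, and apply an automorphism so that $z_{(n,x)}=0$. No constant below depends on $n$ or $x$. For $y\in Z_{n+j}$, write
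$\rho_j(y)=\rho(z_{(n+j,y)})$. For $\gamma\in{\cal C}(x,n,N)$ and $j\leq N$, let
\[
\gamma_j=\{y\in Z_{n+j}:\ \gamma\hbox{ meets }B(y,a^{-n-j})\}.
\]

{\it Step 1.} We claim that there are $i$ and $\delta_1>0$ such that
\begin{equation}\label{length}
\sum_{y\in\gamma_j}\rho_j(y)\geq\delta_1\qquad\hbox{whenever }j=(g+1)\ell\leq N\hbox{ and }g\geq i .
\end{equation}

We build a binary tree of depth $g$ above $\gamma$. Put $r_h=a^{-n-h\ell}$. The chain $\gamma$ has diameter greater than $a^{-n}$, and its steps are
at most $r_g$. So for $1\leq h\leq g$ and each point $p$ of $\gamma$, there is a point $p'$ of $\gamma$ with $r_h\leq|p-p'|\leq2r_h$. Let generation $0$
be the first point of $\gamma$. Give each point $p$ of generation $h-1$ the two children $p$ and $p'$. As $r_{h+1}\leq r_h/9$, all descendants of a point of
generation $h$ lie within $r_h/4$ of it. Hence the $2^h$ points of generation $h$ are $r_h/2$-separated.

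To each point $p$ of generation $h$, assign a vertex $(n+(h+1)\ell,y)$ of $Y$ with $|y-p|<r_{h+1}$. By the separation, this assignment is injective. By
(\ref{fill}), parent and child are at bounded distance in $Y$, and the root is at bounded distance from $(n,x)$. The leaves correspond to points of
$\gamma_j$. Lemma~\ref{binary} now gives $y,y'\in\gamma_j$ with $\sigma(z_{(n+j,y)},z_{(n+j,y')})>\delta$, provided that $g\geq i$.

Any two points of $\gamma_j$ are joined by a sequence of distinct points of $\gamma_j$ with steps at most $(2+\lambda)a^{-n-j}$. By (\ref{fill}),
(\ref{near}) and the triangle inequality for $\sigma$, we get $\delta\leq C\sum_{\gamma_j}\rho_j$. This proves (\ref{length}).

{\it Step 2.} Let $P$ be a positive integer, to be chosen, and let $J=(i+P)\ell$. By (\ref{mass}), at least one of the $P$ values $j=(g+1)\ell$ with
$i\leq g<i+P$ satisfies
\[
\sum_{y\in Z_{n+j}}\rho_j(y)^2\leq K/P .
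\]
Fix such a $j$, and let $N>J$. For each $y\in Z_{n+j}$, let $\omega_y$ be extremal for the $2$-modulus of ${\cal C}(y,n+j,N-j)$. The supports of these
functions have overlap at most some $D$, which depends only on $Z$ and $\lambda$. Define
\[
\omega=\delta_1^{-1}\sum_{y\in Z_{n+j}}\rho_j(y)\,\omega_y .
\]

Let $\gamma\in{\cal C}(x,n,N)$ and $y\in\gamma_j$. Then $\gamma$ meets $B(y,a^{-n-j})$, and it is too large to lie in $B(y,2a^{-n-j})$. So a piece of
$\gamma$, possibly reversed, belongs to ${\cal C}(y,n+j,N-j)$, and the sum of $\omega_y$ over $\gamma$ is at least $1$. By (\ref{length}), $\omega$ is
admissible for ${\cal C}(x,n,N)$. Moreover
\[
\sum\omega^2\leq\frac{DK}{\delta_1^2P}\,M_2(N-j).
\]
Choose $P\geq2DK/\delta_1^2$. Taking the supremum over $n$ and $x$, we get
\[
M_2(N)\leq\frac12\max_{N-J\leq N'<N}M_2(N')\qquad(N>J).
\]
Therefore $M_2(N)\leq C2^{-N/J}$.

{\it Step 3.} An extremal function is supported on at most $Ca^{qN}$ points. By H\"older's inequality, for $p<2$,
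\[
M_p(N)\leq(Ca^{qN})^{1-p/2}M_2(N)^{p/2}.
\]
If $p$ is close enough to $2$, this tends to $0$. By (\ref{mod}), $\Cdim(\partial\Pi)\leq p<2$.
\ep

\noindent{\sc Proof of Lemma \ref{binary}: }
Choose $i$ so that $e^R\sum_{l\geq i}(K2^{-l})^{1/2}\leq1/4$. Let $t=\tanh((i+1)R)$ and $\delta=(1-t^2)^{1/2}/10$. Every vertex $v$ of depth $i$ has
$\|z_v\|\leq t$.

Suppose that $\sigma(z_y,z_{y'})\leq\delta$ for all leaves $y,y'$. Let $\zeta$ be the image of one leaf. Then $\rho(\zeta)\leq\delta$, so $\|\zeta\|\geq t$.
We move the origin towards $\zeta$. Let $o=t\zeta/\|\zeta\|$, let $\theta$ be as in (\ref{aut}), and write $\sigma'(z,z')=\sigma(\theta z,\theta z')$.

For any leaf $y$, (\ref{aut}) gives
\[
\sigma'(z_y,\zeta)^2\leq\frac{(1-t^2)\delta^2}{(1-t)^2}\leq\frac1{25}.
\]
If $v$ has depth $i$, then $\|o-\zeta\|\leq1-t\leq|1-\la z_v,\zeta\ra|$, and so $|1-\la z_v,o\ra|\leq2|1-\la z_v,\zeta\ra|$. Also
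$|1-\la o,\zeta\ra|\leq1-t^2$. Hence
\[
\sigma'(z_v,\zeta)^2\geq\frac12 .
\]

On the other hand, by (\ref{mass}) the average of $\rho(\theta z_v)$ over the $2^l$ vertices of depth $l$ is at most $(K2^{-l})^{1/2}$. Average over the
descending paths from depth $i$ to the leaves, and use (\ref{near}). We find such a path, from $v$ to $y$ say, with $\sigma'(z_v,z_y)\leq1/4$. The triangle
inequality now gives $1/\sqrt2\leq1/4+1/5$, which is false.
\ep

Free groups and hyperbolic surface groups have conformal dimension $0$ and $1$, so their Sobolev spaces are renormable. The conformal dimension is at least the
topological dimension, so the theorem excludes the fundamental group of every closed negatively curved manifold of dimension at least three.

The topology of the boundary does not decide the question. For integers $p\geq5$ and $q\geq3$, consider the group
\[
\Pi_{p,q}=\la\,g_1,\dots,g_p\ :\ g_i^q=1,\ \ g_ig_{i+1}=g_{i+1}g_i\ \ (i\bmod p)\,\ra .
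\]
Its boundary is always the Menger curve. Bourdon \cite{bou} showed that its conformal dimension is $1+\log(q-1)/\log\tau$, where $\tau>1$ and
$\tau+1/\tau=p-2$. Since $p-3<\tau<p-2$, the Sobolev space of a Cayley graph of $\Pi_{p,q}$ is renormable exactly when $q\leq p-2$.

We have not characterized renormability for arbitrary kernels. The necessary conditions coming from Lemma~\ref{tomap} hold for all of them, but the converse in
Theorem~\ref{crit} uses the local nature of the Sobolev norm. We also do not know whether a finitely presented group whose Sobolev space is renormable must be
hyperbolic.

\end{document}
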